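\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}

\title{\bf An Inscribed Ball Approach to Scalar Curvature Equations with Dini Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove interior $C^2$ estimates for the prescribed scalar curvature equation $\sigma_2(\kappa)=f(x,u,Du)$ when $f$ is positive and Dini continuous, and interior $C^{2,\gamma}$ estimates when $f\in C^\gamma$. They hold in every dimension and for all Lipschitz admissible viscosity solutions, with no convexity assumption. The Dini condition cannot be weakened, even for smooth convex solutions. If the scalar curvature only lies between two positive constants, we obtain a $C^{1,\alpha}$ estimate. The proof uses a maximum principle for the balls inscribed in the epigraph and does not differentiate $f$.
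\end{abstract}

\section{Introduction}

Let $M=\{(x,u(x))\}$ be a graph in $\R^{n+1}$, $n\ge2$, with principal curvatures $\kappa[u]$ with respect to the upward normal. Its scalar curvature is $2\sigma_2(\kappa)=2\sum_{i<j}\kappa_i\kappa_j$. We study the equation
\begin{equation}\label{eq}
\sigma_2(\kappa[u])=f(x,u,Du)>0
\end{equation}
on the admissible branch $\kappa\in\Gamma_2=\{\sigma_1>0,\ \sigma_2>0\}$, where it is elliptic. The right-hand side is a function of the position and the normal, as in the Minkowski problem.

For smooth convex solutions with $f=f(x)$, Chen--Jian--Zhou \cite{CJZ} bounded the curvature in the interior in terms of $\inf f$ and the Lipschitz norms of $u$ and $f$. They raised the first two of the following questions, the second for strictly convex solutions.
\begin{itemize}
\item[\bf I] What is the least regularity of $f$ that gives an interior curvature estimate?
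\item[\bf II] Does $f\in C^\gamma$ give an interior $C^{2,\gamma}$ estimate?
\item[\bf III] Do the answers change when convexity is dropped?
\end{itemize}

For smooth $f$, interior curvature estimates are due to Heinz \cite{He} when $n=2$, to Guan--Qiu \cite{GQ} for convex solutions, and to Qiu \cite{Q} when $n=3$. Fan--Shankar \cite{FS} treated $n=4$, with a constant depending on the modulus of continuity of $Du$. Qiu--Yan \cite{QY} proved the estimate for admissible solutions in all dimensions when $f$ is constant. They indicate an extension to $f\in C^2$, and point out that their argument leaves the Schauder problem unresolved. Liang \cite{Li} extended the theorem of \cite{CJZ} to semiconvex solutions, again with Lipschitz $f$.

More is known for the Hessian equation $\sigma_2(D^2u)=f(x)$. Li--Wu \cite{LW} obtained the interior estimate in all dimensions. Chen--Zhou--Zhu \cite{CZZ} allowed $f\in C^\gamma$, and Hung--Liu--Trudinger \cite{HLT} allowed Dini continuous $f$. Lyu \cite{Ly} proved $C^{1,\alpha}$ estimates for $f$ between two positive constants. These results do not apply to \eqref{eq}, since the metric of the graph depends on $Du$ and an average of admissible graphs need not be admissible.

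In this paper we answer Questions {\bf I}--{\bf III}. A continuous $u$ is a \emph{subsolution} of $\sigma_2\ge f$ if every $C^2$ function touching $u$ from above is admissible and satisfies $\sigma_2\ge f$ at the contact point. It is a \emph{supersolution} of $\sigma_2\le f$ if every $C^2$ function that touches $u$ from below, and is admissible at the contact point, satisfies $\sigma_2\le f$ there. A \emph{viscosity solution} is both. Classical admissible solutions are viscosity solutions. A \emph{modulus} is a continuous nondecreasing concave function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. It is \emph{Dini} if $\int_0^1\omega(t)t^{-1}dt<\infty$.

\begin{theorem}\label{T1}
Let $u$ be an $L$-Lipschitz viscosity solution of \eqref{eq} in $B_2\subset\R^n$. Suppose that $0<f_0\le f\le f_1$ and that $f$ has a Dini modulus of continuity $\omega$ in all its variables. Then $u\in C^2(B_2)$ and
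\[
\sup_{B_1}|\kappa[u]|\le\sup_{B_1}|D^2u|\le C(n,L,f_0,f_1,\omega).
\]
If $\omega(t)=at^\gamma$ with $0<\gamma<1$, then $\|D^2u\|_{C^\gamma(B_1)}\le C(n,L,f_0,f_1,a,\gamma)$.
\end{theorem}

\begin{theorem}\label{T2}
Let $u$ be $L$-Lipschitz in $B_2$ and satisfy $0<f_0\le\sigma_2(\kappa[u])\le f_1$ in the viscosity sense. Then $\|Du\|_{C^\alpha(B_{3/2})}\le C$, where $\alpha\in(0,1)$ and $C$ depend only on $n,L,f_0,f_1$.
\end{theorem}

\begin{theorem}\label{T3}
Write $f^j(x)=\sigma_2(\kappa[u_j])(x)$.
\begin{itemize}
\item[(a)] Let $n\ge2$ and let $\omega$ be any modulus that is not Dini. There are smooth convex $u_j$ on $B_2$ such that $|Du_j|\le C$, $C^{-1}\le f^j\le C$, and $f^j$ has modulus $C\omega$, but $|\kappa[u_j](0)|\to\infty$.
\item[(b)] Let $n\ge3$ and $0<\gamma<1$. There are smooth admissible $u_j$ on $B_2$ such that $|u_j|\le C$, $f^j\ge C^{-1}$ and $\|f^j\|_{C^\gamma}\le C$, but $|Du_j(0)|\to\infty$.
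\end{itemize}
\end{theorem}

Thus the Dini condition is the exact answer to Question {\bf I}, with or without convexity. Also, the Lipschitz bound on $u$ cannot be replaced by an $L^\infty$ bound in the estimate for $D^2u$. We do not decide whether it can be so replaced in the estimate for $\kappa$ alone.

We now describe the method. For a point $Z$ above $M$, let $h(Z)^2$ be the least variance of a probability measure on $M$ with barycenter $Z$. An upper bound for the curvature amounts to a bound $Ch(Z)^2$ for the height of $Z$ above $M$. At a point where such a bound is about to fail, the optimal measure is supported on an inscribed sphere. The second variation then compares the curvature below $Z$ with an average of \emph{isometric} copies of the curvatures at the contact points. So the different metrics cause no loss, however far apart the normals are. A slight change of the profile $\sqrt s$ produces a gain that absorbs the oscillation of $f$, and the Dini condition says that the total change is finite. With the profile $s^{1/(1+\alpha)}$ the gain is a factor of order $1/\alpha$. This proves Theorem \ref{T2}, which in turn removes the dependence of $f$ on $Du$.

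Several ideas come from earlier work. The closest in spirit is the three-point maximum principle of \cite{HLT}, which also avoids differentiating the equation. Inscribed balls were used in maximum principles by Andrews \cite{An} and Andrews--Langford--McCoy \cite{ALM}. The variation of a convex envelope follows Alvarez--Lasry--Lions \cite{ALL}, and the gain from a concave profile follows Ishii--Lions \cite{IL}. Localization by a $2$-convex function comes from Chou--Wang \cite{CW} and Mooney \cite{Mo}, and is also used in \cite{CJZ}. Our construction of that function follows the separation scheme of \cite{LW,QY}.

In Section 2 we construct the cut-off function, prove the inequality for inscribed balls, and deduce Theorems \ref{T2} and \ref{T1}. Section 3 contains the examples.

\section{An inscribed ball approach}

We first fix notation. Let $E=(0,\dots,0,1)\in\R^{n+1}$. Functions and forms on $\R^n$ are pulled back to $\R^{n+1}$ by the projection $(x,z)\mapsto x$. For a symmetric form we write $B(\xi)=B(\xi,\xi)$, and for a linear form $\ell^2=\ell\otimes\ell$. On a Euclidean space we identify forms with matrices and put $S\cdot P=\tr(SP)$. For $\phi\in C^2$ let
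\[
W=\sqrt{1+|D\phi|^2},\quad N=\frac{(-D\phi,1)}{W},\quad T=N^\perp,\quad A=\frac{D^2\phi|_T}{W},\quad \sigma_2[\phi]=\sigma_2(A).
\]
Thus $A$ is the second fundamental form of the graph of $\phi$.

The cone $\Gamma_2$ is open and convex, and $\sigma_2^{1/2}$ is concave on it. Adding an element of $\overline\Gamma_2$, such as a nonnegative form, preserves $\Gamma_2$ and does not decrease $\sigma_2$. For $S\in\Gamma_2$, the form $F=F(S)=\sigma_1(S)I-S$ is positive, and $F\cdot S'\ge0$ for all $S'\in\Gamma_2$.

\begin{lemma}\label{Lalg}
Let $S\in\Gamma_2$ have eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. Put $F_i=\sigma_1-\lambda_i$ and $\mu=F_1$. Then $|S|\le\sigma_1$ and
\begin{equation}\label{alg1}
2\sigma_2+\sum_{i\ge2}\lambda_i^2\le2\mu\sigma_1,\qquad F_i\ge\frac{\sigma_1}4\quad(i\ge2).
\end{equation}
If moreover $S\le I$, $P\ge0$ and $0\le a\le\frac1{8n}$, then $\sigma_1(S-aS^2+P)>0$ and
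\begin{equation}\label{alg2}
\sigma_2(S-aS^2+P)\ge\sigma_2(S)+\tfrac12F\cdot P-5n^2a\mu .
\end{equation}
\end{lemma}

\begin{proof}
We have $\sigma_1^2=|S|^2+2\sigma_2$. Hence the left side of the first inequality in \eqref{alg1} equals $\mu(\sigma_1+\lambda_1)$, and $\lambda_2\le\sigma_1/\sqrt2$. This proves \eqref{alg1}. It follows that $F\cdot S^2\le5\mu\sigma_1^2$ and $\sum_{j\ne i}\lambda_j^2\le4\sigma_1F_i$ for every $i$.

If $S\le I$, then $\sigma_1\le n$. So $S'=S-aS^2$ satisfies $\sigma_1(S')>0$, $F(S')\ge F/2$ and $\sigma_2(S')\ge\sigma_2(S)-5n^2a\mu$. Now use $\sigma_2(S'+P)=\sigma_2(S')+F(S')\cdot P+\sigma_2(P)$ and $\sigma_2(P)\ge0$.
\end{proof}

Adding a dummy variable preserves the viscosity inequalities, so we assume $n\ge3$. The map $u\mapsto\tau^{-1}u(x_0+\tau x)$ preserves $L$ and multiplies $\sigma_2$ by $\tau^2$. It is therefore enough to prove estimates on a ball of controlled radius about $0$. Until Section \ref{Sproof}, \emph{$u$ is $L$-Lipschitz on $\overline B_1$ and is a subsolution of $\sigma_2\ge f(x)$ in $B_1$, where $f\ge f_0$ is continuous.} Unless stated otherwise, positive constants $c,C$ depend only on $n,L,f_0$.

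\subsection{A $2$-convex cut-off function}

We use two classical results.
\begin{itemize}
\item[(D)] (Ivochkina \cite{Iv}; see also \cite{ILT}.) Let $n\ge3$ and $0<t\le\frac14$. For any smooth boundary values, $\sigma_2[v]=t$ has a unique admissible solution $v\in C^\infty(\overline B_1)$.
\item[(G)] (Korevaar \cite{Ko}.) For $R<1$, such a solution satisfies $\sup_{B_R}|Dv|\le C$, where $C$ depends only on $n$, $R$, a positive lower bound for $t$, and an upper bound for $\operatorname{osc}v$.
\end{itemize}

\begin{prop}\label{Pcut}
There are $\delta,K>0$ and $R\in(\delta,1)$, depending only on $n,L,f_0$, and a function $Q\in C(\overline B_R)$ with the following properties.
\begin{itemize}
\item[(i)] $Q-u\ge\delta$ in $B_\delta$, $Q-u\le K$ in $B_R$, and $Q\le u$ on $\partial B_R$.
\item[(ii)] At each $x\in B_R$, $Q$ is touched from below by a smooth $q$ with $|Dq(x)|\le K$. If $\phi\in C^2$ has $|D\phi(x)|\le L+1$ and tangent space $T$ at $x$, then
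\[
\big(D^2q+K\,(d(q-\phi))^2\big)\big|_T\in\Gamma_2\quad\text{at }x.
\]
\end{itemize}
\end{prop}

The gap in (i) is essentially the separation theorem of Qiu--Yan \cite[Theorem 3.1]{QY}. We include a proof which differentiates along a family of solutions, and so works on one surface at a time. As in \cite{LW,QY}, a gap is first found on a small ball and then propagated.

\begin{proof}
Put $t_0=\min\{f_0,1\}/12$. Let $\eps_0\in(0,1)$ be fixed at the end; no constant will depend on it. Choose smooth boundary values between $u$ and $u+\eps_0$, and let $v_t$, $t_0\le t\le3t_0$, be the solutions given by (D). By comparison, $v_t\ge u$ and $v_t$ is nonincreasing in $t$.

For $|x_0|=1$ and $\tau>0$, the affine function $u(x_0)+\eps_0+L\tau/2+L(1-x\cdot x_0)/\tau$ lies above $v_t$ on $\partial B_1$, hence in $B_1$. Taking $x=|x|x_0$ and $\tau=\sqrt{1-|x|}$ gives
\begin{equation}\label{bdry}
u\le v_t\le u+\eps_0+3L\sqrt{1-|x|}.
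\end{equation}
By (G), $Dv_t$ is uniformly bounded on compact subsets of $B_1$.

\emph{Step 1: regularization.} Let $\delta'\in(0,1)$ and suppose $\eps_0\le\delta'/8$. In this step constants may depend on $\delta'$. Choose $R\in[\frac34,1)$ with $3L\sqrt{1-R}\le\delta'/8$. Put $R'=(1+R)/2$, and let $L'\ge L+1$ bound every $|Dv_t|$ on $\overline B_{R'}$. For $x\in\overline B_R$ define
\[
Q(x)=\max_{|y|\le R'}\big(v_{t_0}(y)-j|x-y|^2\big)-\delta'/2 .
\]
Take $j$ so large that $L'/j<R'-R$ and $L'^2/j\le\delta'$. Then every maximizer $y$ is interior, and
\[
v_{t_0}-\delta'/2\le Q\le v_{t_0}-\delta'/4 .
\]
By \eqref{bdry}, $Q\le u$ on $\partial B_R$.

The translate $q=v_{t_0}(\cdot+y-x)+\text{const}$ touches $Q$ from below at $x$. Its jet $(p,X)$ at $x$ is admissible, with $\sigma_2=t_0$, $|p|\le L'$ and $X\le2jI$. Such jets form a compact set. We claim that (ii) holds for all $p'=D\phi(x)$ with $|p'|\le L'$.

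If $p'=p$, the inclusion holds with $K=0$. If $p'\ne p$, the two graph metrics agree on $(p-p')^\perp$, and the trace of $X$ on this hyperplane is positive because $F>0$. Hence $\sigma_1$ and $\sigma_2$ of $(X+K(p-p')^2)|_T$ tend to $+\infty$ with $K$. The inclusion is an open condition and is monotone in $K$. By compactness, one $K$ works for all $(p,X,p')$.

\emph{Step 2: a gap on a small ball.} On the graph $\Sigma_t$ of $v_t$ write $H=\sigma_1(A)\ge\sqrt{2t_0}$ and $F=F(A)$. Put $\Delta_F=F^{ij}\nabla_{ij}$ and $|\nabla_F\chi|^2=F^{ij}\chi_i\chi_j$. The tensor $F$ is divergence free, $F\cdot A=2t$, and a function $\chi(x)$ satisfies
\begin{equation}\label{hess}
\nabla^2\chi=D^2\chi|_T+(D\chi\cdot N)A .
\end{equation}
By the implicit function theorem, $v_t$ depends smoothly on $t$. The normal speed $w=-\partial_tv_t/W\ge0$ solves $\Delta_Fw+(F\cdot A^2)w=-1$. In particular
\begin{equation}\label{super}
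\Delta_Fw\le-1 .
\end{equation}

Fix $0\le\chi\in C_c^\infty(B_{1/8})$ with $\int\chi\,dx=1$, and $0\le\chi_1\in C_c^\infty(B_{1/4})$ equal to $1$ on $B_{1/8}$. By \eqref{hess}, $|\Delta_F\chi|\le CH$. Testing \eqref{super} with $\chi$ and using $H=\operatorname{div}(Dv_t/W)$, we get
\[
c\le\int\chi_1(-\partial_tv_t)H\,dx=\frac d{dt}\int\chi_1W\,dx+\int\partial_tv_t\,\frac{D\chi_1\cdot Dv_t}W\,dx .
\]
Let $U=v_{t_0}-v_{2t_0}\ge0$. By convexity of $\sqrt{1+|p|^2}$,
\[
\int\chi_1(W_{2t_0}-W_{t_0})\,dx\le\int U\Big(\chi_1H+\frac{D\chi_1\cdot Dv_t}{W}\Big)\Big|_{t=2t_0}dx\le C\sup_{B_{1/4}}U,
\]
since $H>0$ and $\int\chi_1H\,dx\le C$. Integrating the previous inequality over $[t_0,2t_0]$ now gives $\sup_{B_{1/4}}U\ge c$. By the gradient bound, $U\ge\delta_0$ on a ball $B_\varrho(y_0)$ with $y_0\in B_{1/4}$. Here $\delta_0,\varrho\in(0,\frac18)$ depend only on $n,L,f_0$.

\emph{Step 3: a lower bound for $w$ on that ball.} From now on $2t_0\le t\le3t_0$. Take $Q$ from Step 1 with $\delta'=\delta_0$, and put $\rho=Q-v_t$. Then $\rho\ge\delta_0/2$ on $B_\varrho(y_0)$ and $\rho\le0$ on $\partial B_R$.

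At any point, replace $Q$ by $q$. Step 1 and \eqref{hess} give $\Delta_F\rho+K|\nabla_F\rho|^2\ge-C$, so $\Delta_Fe^{K\rho}\ge-C$. By \eqref{super}, for small $c$ the function $c(e^{K\rho}-1)-w$ has no interior maximum. It is therefore nonpositive, and $w\ge c$ on $B_\varrho(y_0)$.

\emph{Step 4: propagation.} Put $y=x-y_0$ and work over the annulus $\varrho\le|y|\le\frac12$, where $|Dv_t|\le L_0$ for a controlled $L_0$. Regard $p=Dv_t=-(N_1,\dots,N_n)/N_{n+1}$ as a function of $N\in S^n$. On the cap $|p|\le L_0$ set
\[
\Xi(y,N)=e^{K_1\Xi_0},\qquad \Xi_0=b|p|^2-y\cdot p,\qquad b=\frac{\varrho}{4L_0}.
\]
Along a unit speed great circle we have $|\dot p|\ge1$ and $\ddot p=\gamma\dot p$ with $|\gamma|\le C$. Hence, for $K_1$ large,
\begin{equation}\label{Xi1}
\ddot\Xi=K_1\Xi\,\big(K_1\dot\Xi_0^2+\gamma\dot\Xi_0+2b|\dot p|^2\big)\ge c .
\end{equation}
Let $y^T$ be the projection of $(y,0)$ to $T$, so that $|y^T|\ge c$. Moving $N$ in the direction $y^T$ changes $p$ at the rate $-Wy$. Thus
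\begin{equation}\label{Xi2}
\partial_N\Xi(y^T)=K_1\Xi W(|y|^2-2b\,y\cdot p)\ge c .
\end{equation}

Let $\Phi=-|y|^2/2+a\Xi$ on $\Sigma_t$, with $a>0$ small and $a\Xi\le\frac1{32}$. Use a principal frame $e_i$ with $\kappa_1\ge\dots\ge\kappa_n$. Then $\nabla_iN=-\kappa_ie_i$, and $\Delta_FN$ is normal by the Codazzi equations, since $\sigma_2$ is constant. The mixed derivatives of $\Xi$ contribute $O(\sum F_i|\kappa_i|)$ to $\Delta_F\Xi$, which we absorb by Cauchy's inequality and \eqref{Xi1}. We obtain
\[
\Phi_i=-y\cdot e_i-a\kappa_i\,\partial_N\Xi(e_i)+O(a),\qquad \Delta_F\Phi\ge ca\sum F_i\kappa_i^2-CH .
\]

Suppose that $\Delta_F\Phi<0$ at a point. By \eqref{alg1}, $a|\kappa_i|\le C\sqrt a$ for $i\ge2$. If $|\Phi_i|\ge\sqrt a$ for some $i\ge2$, then $|\nabla_F\Phi|^2\ge aH/4$. Otherwise $y^T=(y\cdot e_1)e_1+O(\sqrt a)$. In that case, for small $a$, we can orient $e_1$ so that $y\cdot e_1\ge c$, and \eqref{Xi2} gives $\partial_N\Xi(e_1)\ge c$. Then $|\Phi_1|\ge ca\kappa_1$. Since $F_1\ge t/H$ and $\kappa_1\ge H/n$, we get $|\nabla_F\Phi|^2\ge ca^2H$.

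Fix such an $a$. We have shown that $\Delta_Fe^{K_2\Phi}\ge0$ on the annulus for $K_2$ large. Moreover $\Phi\le\frac1{32}$ everywhere, $\Phi\le-\frac3{32}$ on $|y|=\frac12$, and $\Phi\ge-\frac1{32}$ where $|y|\le\frac14$. Step 3 and the maximum principle give
\[
w\ge c\,(e^{K_2\Phi}-e^{-3K_2/32})
\]
on the annulus. Hence $w\ge c$ at $x=0$, whether or not $0\in B_\varrho(y_0)$.

Integrating in $t$, we find $v_{t_0}(0)-u(0)\ge v_{2t_0}(0)-v_{3t_0}(0)\ge c$. So $v_{t_0}-u\ge2\delta$ in $B_\delta$ for a controlled $\delta<\frac12$. Fix $\eps_0=\min\{\delta_0,\delta\}/8$, take $Q$ from Step 1 with $\delta'=\delta$, and enlarge $K$ so that $K\ge1+3L$.
\end{proof}

\subsection{An inequality for inscribed balls}

Let $M$ be the graph of $u$ over $\overline B_1$. Define $h:\R^{n+1}\to[0,\infty]$ by
\[
h(Z)^2=\inf\Big\{\sum t_i|Y_i-Z|^2:\ Y_i\in M,\ t_i>0,\ \sum t_i=1,\ \sum t_iY_i=Z\Big\}.
\]
Then $h^2+|\cdot|^2$ is the convex envelope of the restriction of $|\cdot|^2$ to $M$. By Carath\'eodory's theorem and compactness, $h$ is lower semicontinuous and the infimum is attained whenever it is finite. The function $z-u(x)$ is Lipschitz and vanishes on $M$, so
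\begin{equation}\label{lip}
z-u(x)\le\sqrt{1+L^2}\;h(x,z).
\end{equation}

We use the theorem on sums \cite[Theorem 3.2]{CIL}. Let $u_i$ be upper semicontinuous on locally compact sets $\mathcal O_i\subset\R^{n_i}$, let $\Phi\in C^2$, and suppose $\sum u_i(x_i)-\Phi$ has a local maximum on $\prod\mathcal O_i$. The theorem says that for each $\eps>0$ there are $X_i$ such that, at that point,
\[
(D_{x_i}\Phi,X_i)\in\overline J^{2,+}_{\mathcal O_i}u_i,\qquad \operatorname{diag}(X_i)\le D^2\Phi+\eps(D^2\Phi)^2 .
\]

\begin{lemma}\label{Lball}
Suppose $G\in C^2$ touches $h$ from below at $Z=(x,z)$, where $z>u(x)$. At $Z$ put
\[
g=I+(dG)^2,\qquad r=G\sqrt{1+|DG|^2},
\]
and assume $|x|+2r<1$. Then there are finitely many points $y_i\in B_1$ and weights $t_i>0$, with $\sum t_i=1$ and $\sum t_i|y_i-x|\le G$, and there are $n$-dimensional Euclidean spaces $T_i$, forms $S_i\in\Gamma_2$ on $T_i$, and linear maps $\pi_i:\R^{n+1}\to T_i$, such that
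\[
S_i\le I,\qquad \sigma_2(S_i)\ge r^2f(y_i),\qquad |\pi_i\xi|^2\le g(\xi),
\]
and
\begin{equation}\label{master}
(g+G\,D^2G)(\xi)\le B(\xi):=\sum t_i(I-S_i)(\pi_i\xi)\qquad\text{for all }\xi\in\R^{n+1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $Y_i=(y_i,u(y_i))$ and $t_i$ realize $h(Z)=G(Z)>0$, and put $O=Z+G\,DG$. The convex function $h^2+|\cdot|^2$ is touched from below by $G^2+|\cdot|^2$, so it lies above the tangent plane of the latter at $Z$. On $M$ this reads $|Y-O|\ge r$. Since $\sum t_i|Y_i-O|^2=G^2+|Z-O|^2=r^2$, equality holds at each $Y_i$.

The open ball $B_r(O)$ contains $Z$, misses $M$, and its closure projects into $B_1$. So it lies above $M$. As $u$ is Lipschitz, $N_i=(O-Y_i)/r$ satisfies $N_i\cdot E>0$. Let $T_i=N_i^\perp$ and $\mathcal H=g+G\,D^2G$.

We split each $Y_i$ into $m$ copies; this will give the bound $S_i\le I$. For $Y_{ij}\in M$ near $Y_i$, $1\le j\le m$, and weights $\tilde t_i$ near $t_i$ with sum $1$, set
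\[
\tilde Z=\sum_{i,j}\frac{\tilde t_i}mY_{ij},\qquad
\Phi=\sum_{i,j}\frac{\tilde t_i}m|Y_{ij}-O|^2-\big(|\tilde Z-O|^2+G(\tilde Z)^2\big).
\]
Then $\Phi\ge h(\tilde Z)^2-G(\tilde Z)^2\ge0$, with equality at the original configuration. The expression in parentheses has gradient $0$ and Hessian $2\mathcal H$ at $Z$. Also $D_{Y_{ij}}\Phi=-2t_irN_i/m$.

Apply the theorem on sums to $-\Phi$, with the zero function on each copy of $M$ and on the open set of weights. The matrix belonging to the weights is nonnegative, and we discard it. If $(-aN,X)\in J_M^{2,+}0$ at a point, with $a>0$ and $N\cdot E>0$, then for every $\eps'>0$ the graph $M$ is touched from above there by a graph with normal $N$ and second fundamental form $(X+\eps'I)|_{N^\perp}/a$. The subsolution property therefore applies to $X|_{N^\perp}/a$, and it passes to limits of such jets.

Consequently the forms $S_{ij}=\frac m{2t_i}X_{ij}|_{T_i}$ lie in $\Gamma_2$ and satisfy $\sigma_2(S_{ij})\ge r^2f(y_i)$. Take $\eps$ small in terms of $m$. For $\xi_{ij}\in T_i$ and $\sum\tau_i=0$, the matrix inequality gives
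\[
\mathcal H\Big(\sum_{i,j}\frac{t_i}m\xi_{ij}+\sum_i\tau_iY_i\Big)\le\sum_{i,j}\frac{t_i}m(I-S_{ij})(\xi_{ij})+m^{-2}\Big(\sum|\xi_{ij}|^2+|\tau|^2\Big).
\]
Here the mixed terms $\tau_i(Y_i-O)\cdot\xi_{ij}$ in $D^2\Phi$ vanish because $\xi_{ij}\perp N_i$.

Using a single nonzero $\xi_{ij}$ shows that $S_{ij}\le(1+O(1/m))I$. So these forms are bounded. Average them over $j$, use the concavity of $\sigma_2^{1/2}$, and let $m\to\infty$ along a subsequence. We obtain $S_i\in\Gamma_2$ with $S_i\le I$ and $\sigma_2(S_i)\ge r^2f(y_i)$, such that
\begin{equation}\label{var}
\mathcal H(\xi)\le\sum t_i(I-S_i)(\xi_i)\quad\text{whenever }\xi_i\in T_i,\quad \xi-\sum t_i\xi_i\in V,
\end{equation}
where $V=\operatorname{span}\{Y_i-Z\}=\{\sum\tau_iY_i:\sum\tau_i=0\}$.

It remains to choose $\xi_i$. Write $\xi=\xi'+\xi''$ and $O-Z=a+b$, with $\xi',a\in V$ and $\xi'',b\perp V$. Then $O-Y_i=a_i+b$ with $a_i\in V$, and $|a_i|^2=r^2-|b|^2=G^2+|a|^2$. Define
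\[
\pi_i\xi=\xi''-\frac{\xi\cdot b}{|a_i|^2}\,a_i .
\]
Then $\pi_i\xi\in T_i$ and $\pi_i\xi-\xi\in V$, so \eqref{var} gives \eqref{master}. Finally $\xi\cdot b=G\,dG(\xi)-\xi'\cdot a$. By the Cauchy--Schwarz inequality,
\[
|\pi_i\xi|^2=|\xi''|^2+\frac{(\xi\cdot b)^2}{G^2+|a|^2}\le|\xi''|^2+dG(\xi)^2+|\xi'|^2=g(\xi).\qedhere
\]
\end{proof}

\subsection{Pogorelov-type estimates}

Take $Q,K,R$ from Proposition \ref{Pcut} and fix $\beta=4(1+K^2)$. Let $\psi\in C[0,\infty)\cap C^2(0,\infty)$ satisfy $\psi(0)=0$ and, for $s>0$,
\begin{equation}\label{psi}
\psi>0,\qquad\frac1{2s}\le\frac{\psi'}\psi\le\frac1s,\qquad\frac{\psi\psi''}{(\psi')^2}=\eta(s)-1,\qquad0<\eta\le1 .
\end{equation}
Given $\theta>0$, call $\phi\in C^2$ a \emph{contact function} at $Z=(x,z)$, $x\in B_R$, if
\[
u(x)<\phi(x)<\min\{z,Q(x)\},\qquad|D\phi(x)|\le L+1,
\]
and $(\tilde x,\tilde z)\mapsto\theta\,\psi(\tilde z-\phi(\tilde x))\,(Q-\phi)^\beta(\tilde x)$ touches $h$ from below at $Z$. Replacing $Q$ by $q$, we see that the $C^2$ function
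\[
G=\theta\,\psi(s)\rho^\beta,\qquad s=z-\phi,\qquad\rho=q-\phi,
\]
also touches $h$ from below at $Z$. At $Z$ put
\[
k=G\psi'/\psi,\qquad\eps=\beta G/\rho,\qquad\eta=\eta(s).
\]
We have $\rho\le K$, and $s\le2L$ because $Z$ lies in the convex hull of $M$. From \eqref{lip} and \eqref{psi},
\begin{equation}\label{small}
s\le z-u(x)\le CG,\quad k\ge c,\quad G+\eps\le C\theta\psi(s),\quad(G+\eps)k\le C\theta^2\frac{\psi(s)^2}s .
\end{equation}
All constants in \eqref{small} and in the next lemma are independent of $\psi$ and $\theta$.

\begin{lemma}\label{Lkey}
There is $c_0>0$ with the following property. If $\phi$ is a contact function with $(G+\eps)k\le c_0$ and $\eps\le c_0\eta$, then $\phi$ is admissible at $x$, and:
\begin{itemize}
\item[(a)] $\sigma_2[\phi](x)\ge(1+c\eta)\big(\sum t_i\sqrt{f(y_i)}\big)^2$, with $t_i,y_i$ as in Lemma \ref{Lball};
\item[(b)] if $\eta=1-\alpha\ge\frac12$ and $\sigma_2[\phi](x)\le\Lambda$, then $f_0\le C\Lambda\,(\alpha+\eps+\sqrt\Lambda\,Gk)$.
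\end{itemize}
\end{lemma}

\begin{proof}
Let $W,N,T,A$ belong to $\phi$ at $x$, so that $Ds=WN$ and $T=\ker ds$. Put $\ell=\eps\,d\rho$. Then $|\ell|\le C\eps$, $\ell(E)=0$ and $dG=k\,ds+\ell$. In particular $r\le CGk$, so Lemma \ref{Lball} applies when $c_0$ is small. Direct differentiation gives
\begin{equation}\label{cA}
\cA:=-G\,D^2G=(1-\eta)k^2(ds)^2-2k\,ds\,\ell-\Big(1-\frac1\beta\Big)\ell^2+G(k+\eps)D^2\phi-G\eps D^2q,
\end{equation}
where $ds\,\ell$ is the symmetric product. By \eqref{master}, $\cR:=\cA-g+B\ge0$. Also $B\ge0$.

Put $\tilde r=G(k+\eps)W$. Since $|DG|\ge kW-C\eps$, we have $\tilde r\le(1+C\eps)r$. Restricting \eqref{cA} to $T$ gives
\begin{equation}\label{onT}
\tilde rA=\cA|_T+\Big(1-\frac{1+K\rho}\beta\Big)\ell^2+G\eps\big(D^2q+K(d\rho)^2\big)\big|_T .
\end{equation}
The coefficient of $\ell^2$ is at least $\frac34$, and the last term lies in $\Gamma_2$.

\emph{Step 1: averaging over isometries.} On $T$ we have $g=I+\ell^2$. Let $J=(I+\ell^2)^{1/2}$ on $T$. Each $\pi_iJ^{-1}:T\to T_i$ is a contraction between $n$-dimensional Euclidean spaces. By the singular value decomposition, it is a convex combination $\sum_jc_{ij}U_{ij}$ of isometries. Put
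\[
S=\sum t_ic_{ij}U_{ij}^*S_iU_{ij}.
\]
Then $S\in\Gamma_2$, $S\le I$, $\sigma_1(S)=\sum t_i\sigma_1(S_i)$, and
\begin{equation}\label{S}
\sigma_2(S)\ge r^2\Big(\sum t_i\sqrt{f(y_i)}\Big)^2 .
\end{equation}
The nonnegative forms $I-S_i$ are convex functions, so $B\le g-JSJ$ on $T$. Hence
\begin{equation}\label{P}
P:=\cA|_T-JSJ=\cR|_T+(g|_T-JSJ-B|_T)
\end{equation}
is a sum of two nonnegative forms. Since each $\pi_i$ is a contraction on $(\R^{n+1},g)$, we also have
\begin{equation}\label{trB}
\tr_gB\le\sum t_i\tr(I-S_i)=n-\sigma_1(S).
\end{equation}

\emph{Step 2: we show that $\tr P\ge c\eta$.} Let $\xi_0$ be $g$-orthogonal to $T$, with $ds(\xi_0)=1$. If $\ell_T\in T$ is the vector dual to $\ell|_T$, then
\[
\xi_0=N/W-dG(\xi_0)\,\ell_T,\qquad dG(\xi_0)\,(1+|\ell_T|^2)=k+\ell(N)/W .
\]
So $\xi_0=N/W+O(\eps k)$ and $g(\xi_0)\le Ck^2$. The vector $\zeta_0=E-\xi_0$ lies in $T$, and $g(\zeta_0)+B(\zeta_0)\le C$.

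The trace of $g|_T-JSJ$ with respect to $g|_T$ is $n-\sigma_1(S)$. Since $g\ge I$ and $k\ge c$, \eqref{P} and \eqref{trB} give
\begin{equation}\label{trP}
\tr P\ge\tr_{g|_T}P\ge\tr_{g|_T}\cR+\frac{B(\xi_0)}{g(\xi_0)}\ge\frac c{k^2}\big(\cR(\zeta_0)+B(\xi_0)\big).
\end{equation}
The forms $\ell$, $D^2\phi$ and $D^2q$ annihilate $E$. So, for small $c_0$, \eqref{cA} gives
\[
(B-\cR)(E,\xi_0)=(g-\cA)(E,\xi_0)=E\cdot\xi_0+\eta k^2+2k\,\ell(\xi_0)\ge\frac1{2W^2}+\eta k^2 .
\]
On the other hand, $E=\xi_0+\zeta_0$, and therefore
\[
-\cR(E,\xi_0)=-\cR(\xi_0+\tfrac12\zeta_0)+\tfrac14\cR(\zeta_0)\le\tfrac14\cR(\zeta_0),
\]
\[
B(E,\xi_0)\le B(\xi_0)+\sqrt{B(\xi_0)B(\zeta_0)}\le CB(\xi_0)+\frac1{2W^2}.
\]
Thus $\eta k^2\le C(B(\xi_0)+\cR(\zeta_0))$, and \eqref{trP} proves the claim.

\emph{Step 3: proof of (a).} We have $J=I+j\ell^2$ with $0<j\le\frac12$. For $\zeta\in T$ and small $\eps$,
\[
S(J\zeta)=S(\zeta)+2j\,\ell(\zeta)\,S\zeta\cdot\ell_T+j^2\ell(\zeta)^2S(\ell_T)\ge S(\zeta)-\tfrac34\ell(\zeta)^2-C\eps^2|S\zeta|^2 .
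\]
By \eqref{onT} and \eqref{P}, $\tilde rA-(S-C\eps^2S^2+P)\in\Gamma_2$. Let $F$ and $\mu$ belong to $S$. Step 2 gives $F\cdot P\ge c\eta\mu$. As $\eps\le c_0\eta$, \eqref{alg2} shows that $A\in\Gamma_2$ and
\begin{equation}\label{gain}
(1+C\eps)\,r^2\sigma_2(A)\ge\sigma_2(S)+\tfrac14F\cdot P .
\end{equation}
By \eqref{alg1}, $\mu\ge\sigma_2(S)/n$. So the right side is at least $(1+c\eta)\sigma_2(S)$. Now (a) follows from \eqref{S}, after decreasing $c$ and $c_0$.

\emph{Step 4: proof of (b).} Put $d=\sqrt\Lambda\,r$ and $\sigma=\sigma_1(S)$. By \eqref{gain}, $F\cdot P\le Cd^2$, and hence $\mu\le Cd^2$. Let $T_0\subset T$ be the orthogonal complement of a top eigenvector of $S$. By \eqref{alg1}, on $T_0$ we have $S\le CdI$ and $P\le C(d^2/\sigma)I$. So
\[
\cA(\zeta)=S(J\zeta)+P(\zeta)\le C(\eps+d+d^2/\sigma)|\zeta|^2\qquad(\zeta\in T_0).
\]
For such $\zeta$ and $\tau\in\R$, \eqref{cA} gives
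\[
\cA(\zeta+\tau E)=\cA(\zeta)-2k\tau\,\ell(\zeta)+\alpha k^2\tau^2,
\]
while $g(\zeta+\tau E)=|\zeta+\tau E|^2+(k\tau+\ell(\zeta))^2\ge c(|\zeta|^2+k^2\tau^2)$. Therefore
\[
g-B\le\cA\le C(\alpha+\eps+d+d^2/\sigma)\,g
\]
on the hyperplane $T_0\oplus\R E$ of $\R^{n+1}$. In the remaining $g$-orthogonal direction we use $g-B\le g$. Taking the trace and using \eqref{trB},
\[
1+\sigma\le\tr_g(g-B)\le1+C(\alpha+\eps+d+d^2/\sigma).
\]
Hence $\sigma\le C(\alpha+\eps+d)$. Finally, \eqref{S} and \eqref{alg1} give
\[
f_0r^2\le\sigma_2(S)\le\mu\sigma\le C\Lambda r^2(\alpha+\eps+d),
\]
which proves (b).
\end{proof}

\begin{prop}\label{Ppog}
Suppose in addition that one of the following holds.
\begin{itemize}
\item[(1)] $u$ is a supersolution of $\sigma_2\le f_1$.
\item[(2)] $u$ is a supersolution of $\sigma_2\le f(x)$, and $f$ has a Dini modulus $\omega$.
\end{itemize}
Then there are $\theta>0$ and $\alpha\in(0,1]$ such that
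\begin{equation}\label{pog}
\theta\,(z-u(x))^{1/(1+\alpha)}\,(Q-u)_+^\beta(x)\le h(x,z)\qquad\text{for }x\in B_R,\ z>u(x).
\end{equation}
In case (1), $\theta$ and $\alpha$ depend only on $n,L,f_0,f_1$. In case (2), $\alpha=1$ and $\theta$ depends only on $n,L,f_0,\omega$.
\end{prop}

\begin{proof}
Put $\bar f=f_1$ in case (1) and $\bar f=f$ in case (2). We first choose $\psi$ and $\theta$ so that every contact function is admissible at $x$ and, for some fixed $c'>0$, satisfies
\begin{equation}\label{strict}
\sigma_2[\phi](x)\ge\bar f(x)+c'(\phi(x)-u(x)).
\end{equation}

In case (1), take $\psi=s^{1/(1+\alpha)}$ with $\alpha\le\frac12$. Then \eqref{psi} holds with $\eta=1-\alpha$, and $\psi^2/s\le C$ for $s\le2L$. By \eqref{small}, $(G+\eps)k+\eps\le C\theta^2$. Let $\Lambda=f_1+1$. If $\alpha$ and $\theta$ are small, Lemma \ref{Lkey} applies and the inequality in (b) fails. So $\sigma_2[\phi](x)>f_1+1$. This gives \eqref{strict}, because $\phi(x)-u(x)\le K$.

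In case (2), let $C_*\ge1$ be fixed below and put
\[
\eta(s)=\min\{1,\ C_*(\omega(\sqrt s)+\sqrt s)\},\qquad l(s)=\int_0^s(2-\eta(\tau))\,d\tau,
\]
\[
\psi(s)=\sqrt s\,\exp\int_0^s\Big(\frac1{l(\tau)}-\frac1{2\tau}\Big)d\tau .
\]
The last integrand lies between $0$ and $\eta(\tau)/(2\tau)$, so the Dini condition makes the integral finite. Since $\psi/\psi'=l$, \eqref{psi} holds. Moreover $\sqrt s\le\psi\le C_\psi\sqrt s$ on $(0,2L]$, with $C_\psi$ depending only on $L,C_*,\omega$.

By \eqref{small}, at a contact point $G+\eps\le CC_\psi\theta\sqrt s$ and $\sqrt s\le CC_\psi\theta$. So for small $\theta$ we have $G\le\sqrt s$ and $\eta=C_*(\omega(\sqrt s)+\sqrt s)$, and Lemma \ref{Lkey} applies. By the concavity of $\omega$,
\[
\sum t_i\sqrt{f(y_i)}\ge\sqrt{f(x)}-\frac{\omega(G)}{\sqrt{f_0}}\ge\sqrt{f(x)}\Big(1-\frac\eta{C_*f_0}\Big).
\]
The constant $c$ in (a) does not depend on $\psi$. We may therefore fix $C_*$ so large that (a) gives $\sigma_2[\phi](x)\ge(1+c\eta/2)f(x)$. This implies \eqref{strict}, because $\phi(x)-u(x)\le CG\le C\sqrt s\le C\eta$.

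Now consider the set
\[
\mathcal K=\big\{(x,z,b):\ x\in\overline B_R,\ u(x)\le b\le z,\ h(x,z)\le\theta\,\psi(z-b)(Q(x)-b)_+^\beta\big\}.
\]
It is compact and contains each point $(x,u(x),u(x))$. Let $\bar u(x)$ be the largest $b$ with $(x,z,b)\in\mathcal K$ for some $z$. Then $\bar u\ge u$ is upper semicontinuous. It suffices to prove $\bar u=u$, since \eqref{pog} then follows on letting $b\downarrow u(x)$.

Suppose $\bar u(x)>u(x)$ and $(x,z,\bar u(x))\in\mathcal K$. Then $h(x,z)>0$ by \eqref{lip}. So $\bar u(x)<\min\{z,Q(x)\}$, and in particular $x\notin\partial B_R$. Any $\phi\in C^2$ touching $\bar u$ from above at $x$, with $|D\phi(x)|\le L+1$, is a contact function at $(x,z)$. Indeed, if $\theta\psi(\tilde z-\phi)(Q-\phi)^\beta>h$ at a nearby point $(\tilde x,\tilde z)$, then $(\tilde x,\tilde z,b)\in\mathcal K$ for some $b>\phi(\tilde x)$. This contradicts $\bar u\le\phi$.

Assume that $b_0=\max(\bar u-u)>0$. Maximize $\bar u(x)-u(y)-\frac j2|x-y|^2$ over $\overline B_R\times\overline B_R$. Along a subsequence, the maximum points $x_j,y_j$ converge to a common interior point, and $\bar u(x_j)-u(x_j)\to b_0$. The vector $p_j=j(x_j-y_j)$ satisfies $|p_j|\le L$. The theorem on sums gives
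\[
(p_j,X_j)\in\overline J^{2,+}\bar u(x_j),\qquad(p_j,Y_j)\in\overline J^{2,-}u(y_j),\qquad X_j\le Y_j .
\]
Inequality \eqref{strict} passes to limits of jets. So for large $j$ the jet $(p_j,X_j)$ is admissible, and then so is $(p_j,Y_j)$. Writing $\sigma_2(p,X)$ for the value of the operator on a jet, we get
\[
\bar f(x_j)+c'b_0/2\le\sigma_2(p_j,X_j)\le\sigma_2(p_j,Y_j)\le\bar f(y_j).
\]
This contradicts the continuity of $\bar f$.
\end{proof}

\subsection{Proof of Theorems \ref{T2} and \ref{T1}}\label{Sproof}

Constants may now depend on all the data of the theorems. We first show that \eqref{pog} implies a $C^{1,\alpha}$ bound near the origin, for any $\alpha\in(0,1]$.

Let $x\in B_\delta$ be the barycenter of points $y_i\in\overline B_\tau(x)\subset B_1$ with weights $t_i$, and let $z=\sum t_iu(y_i)$. Then $h(x,z)\le C\tau$. By \eqref{pog} and Proposition \ref{Pcut}(i),
\begin{equation}\label{semi}
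\sum t_iu(y_i)-u(x)\le C\tau^{1+\alpha}.
\end{equation}
Fix $x\in B_{\delta/2}$ and $\tau<\delta/2$. Let $l$ be an affine function supporting, at $x$, the concave envelope of $u$ on $\overline B_\tau(x)$. Then $U=l-u\ge0$ in that ball, and $U(x)\le C\tau^{1+\alpha}$ by \eqref{semi}.

Upper test functions for $u$ have positive mean curvature and gradient at most $L$. Hence $U$ is a supersolution of a uniformly elliptic Pucci equation. By the weak Harnack inequality \cite[Chapter 4]{CC}, $U\le C\tau^{1+\alpha}$ on $B_{\tau/2}(x)$ outside a set of measure less than $\frac12|B_{\tau/4}|$. Each $\tilde x\in B_{\tau/4}(x)$ is the midpoint of two points of $B_{\tau/2}(x)$ outside this set. Applying \eqref{semi} at $\tilde x$ gives $U(\tilde x)\le C\tau^{1+\alpha}$.

Thus $|u-l|\le C\tau^{1+\alpha}$ on $B_{\tau/4}(x)$, at all such points and scales. This is a $C^{1,\alpha}$ bound on $B_{\delta/4}$.

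\begin{proof}[Proof of Theorem \ref{T2}]
Apply the preceding argument, with case (1) of Proposition \ref{Ppog} and $f\equiv f_0$, to $4u(x_0+x/4)$ for each $x_0\in\overline B_{3/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Theorem \ref{T2}, $u$ is locally $C^{1,\alpha}$. So it solves $\sigma_2=\tilde f(x)$, where $\tilde f(x)=f(x,u(x),Du(x))$ has the local modulus $\omega(Ct^\alpha)$. This modulus is again Dini. Case (2) of Proposition \ref{Ppog} and the argument above give local $C^{1,1}$ bounds for $u$.

The rest is the standard perturbation argument for uniformly elliptic equations. Now $\tilde f$ has the modulus $\omega(Ct)$, and the equation holds almost everywhere with jets in a compact admissible set. Fix $x_0$. For almost every $x$ near $x_0$, $D^2u(x)$ lies in a fixed compact set of matrices that are admissible for the gradient $Du(x_0)$. Let $\mathcal G$ be the infimum of the tangent planes of $X\mapsto\sigma_2(Du(x_0),X)^{1/2}$ at the points of that set. It is concave and uniformly elliptic, and
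\[
|\mathcal G(D^2u)-\tilde f(x_0)^{1/2}|\le C\omega_1(|x-x_0|)\quad\text{a.e.},\qquad\omega_1(t)=\omega(t)+t .
\]

Let $e(\tau)=\tau^{-2}\inf\|u-\Pi\|_{L^\infty(B_\tau(x_0))}$, where the infimum is over quadratic polynomials with $\mathcal G(D^2\Pi)=\tilde f(x_0)^{1/2}$. Compare $u$ with the solution of $\mathcal G=\tilde f(x_0)^{1/2}$ in $B_\tau(x_0)$ that has the same boundary values. The Alexandrov--Bakelman--Pucci and Evans--Krylov estimates \cite[Chapters 3, 6, 8]{CC} give
\[
e(\vartheta\tau)\le\tfrac12e(\tau)+C\omega_1(\tau)
\]
for a fixed $\vartheta\in(0,1)$. By the Dini condition, $\sum_je(\vartheta^j\tau)$ converges, locally uniformly in $x_0$. Hence $u\in C^2$.

If $\omega(t)=at^\gamma$, the same inequality gives local $C^{2,\gamma'}$ bounds for some $\gamma'\in(0,\gamma)$. For small $y$, the difference $u_y=u(\cdot+y)-u$ then solves a uniformly elliptic linear equation with $C^{\gamma'}$ coefficients. Its right side $\tilde f(\cdot+y)-\tilde f$ has $C^{\gamma'}$ norm at most $C|y|^{\gamma-\gamma'}$, and $|u_y|\le L|y|$. The Schauder estimate gives $[D^2u_y]_{C^{\gamma'}}\le C|y|^{\gamma-\gamma'}$ locally. Therefore
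\[
|D^2u(x+y)-2D^2u(x)+D^2u(x-y)|\le C|y|^\gamma .
\]
Since $\gamma<1$, this is the required $C^\gamma$ bound for $D^2u$.
\end{proof}

\section{Sharpness of the assumptions}

\begin{proof}[Proof of Theorem \ref{T3}(a)]
It suffices to treat $n=2$ and then add dummy variables. Let $\tilde\omega(r)=\int\omega(r\tau)\chi(\tau)\,d\tau$, where $0\le\chi\in C_c^\infty(\frac12,1)$ has integral $1$. Then $\omega/2\le\tilde\omega\le\omega$ and $r^m|\tilde\omega^{(m)}(r)|\le C_m\omega(r)$.

Fix $j$ and a smooth function $\Theta$ equal to $0$ on $(-\infty,0]$ and to $j$ on $[1,\infty)$. For small $\eps>0$ and $r=|x|$, set
\[
b(r)=\Theta\Big(\eps\int_r^\eps\frac{\tilde\omega(t)}t\,dt\Big),\qquad u_j(x)=\tfrac12\big(e^{b(r)}x_1^2+e^{-b(r)}x_2^2\big).
\]
For $r\ge\eps$ we have $u_j=|x|^2/2$. Since $\omega$ is not Dini, $b=j$ near $r=0$. So $u_j$ is smooth and has the principal curvature $e^j$ at the origin.

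We have $r^m|b^{(m)}|\le C_j\eps\,\omega(r)$ for $m=1,2,3$. Hence $D^2u_j=\operatorname{diag}(e^b,e^{-b})+O_j(\eps\,\omega(r))$, and
\[
|\det D^2u_j-1|+r\,|D\det D^2u_j|\le C_j\eps\,\omega(r).
\]
Since $\omega(r)/r$ is nonincreasing, $\det D^2u_j$ has modulus $C_j\eps\,\omega$. Also $|Du_j|+|D(W^{-4})|\le C_j\eps$ in $B_\eps$.

Choose $\eps$ small in terms of $j$. Then $u_j$ is convex and $|Du_j|\le2$. The function $f^j=W^{-4}\det D^2u_j$ lies between two fixed positive constants. It has modulus $C\omega$ with $C$ independent of $j$, because $t\le C\omega(t)$ for $0\le t\le4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(b)]
For $r=|x|$ near $1$ and $j$ large, define a radial function by $u_j(1)=0$ and
\[
\frac{u_j'}{\sqrt{1+(u_j')^2}}=b(r):=1-\big(j^{-2}+(r-1)^2\big)^{(1+\gamma)/2}.
\]
The principal curvatures are $b',b/r,\dots,b/r$, so
\[
f^j=(n-1)\frac{bb'}r+\binom{n-1}2\frac{b^2}{r^2}.
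\]
On a fixed small neighborhood of $r=1$, the function $b$ is close to $1$, while $b'$ is small and bounded in $C^\gamma$. Since $n\ge3$, $u_j$ is admissible there, $f^j\ge c$, and $\|f^j\|_{C^\gamma}\le C$.

The bound $|u_j'|\le|r-1|^{-(1+\gamma)/2}$ is integrable, so the $u_j$ are uniformly bounded. But $u_j'(1)\to\infty$. Restrict to a small ball centered on the unit sphere and rescale it to $B_2$.
\end{proof}

\end{document}
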